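\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[lined,algoruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}

\title{On finding maximal $k$-edge-connected subgraphs\\ in almost-linear time for every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximal $k$-edge-connected subgraphs of an undirected graph with $n$ vertices, $m$ edges and polynomially bounded integer weights, with no restriction on $k$. We obtain the following results.
$(1)$ A Las Vegas algorithm that computes these subgraphs in $m^{1+o(1)}$ expected time. Such a bound was known only for small $k$. For unrestricted $k$, the best bound was $\widetilde O(m\cdot\min\{m^{3/4},n^{4/5}\})$.
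$(2)$ A Monte Carlo algorithm that maintains them under edge deletions in $m^{1+o(1)}$ total time, with constant query time.
$(3)$ The exact strengths of all edges in $m^{1+o(1)}$ expected time, as well as incremental and fully dynamic algorithms for every $k$.
$(4)$ A fully dynamic data structure that reports pairwise edge-connectivities up to $c$ in $c^{O(1)}m^{o(1)}$ amortized time.
$(5)$ A reduction showing that a truly subquadratic incremental algorithm, even for $k=3$, would solve B\"uchi games in truly subquadratic time.
\end{abstract}

\section{Introduction}

A dynamic algorithm keeps the answer to a graph problem up to date while the graph changes. It is \emph{decremental} when edges are only deleted, \emph{incremental} when they are only inserted, and \emph{fully dynamic} when both can happen. For the problem considered here, even the static version is naturally decremental, because removing one small cut may create others.

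Let $G=(V,E)$ be an undirected multigraph with $n$ vertices, $m$ edges and no isolated vertices. Its edges have positive integer weights bounded by a polynomial in $m$. For $X\subseteq V$, let $G[X]$ be the subgraph induced by $X$, and let $d_G(X)$ be the total weight of the edges leaving $X$. The \emph{edge-connectivity} $\lambda_G(x,y)$ is the least value of $d_G(X)$ over the sets $X$ that contain $x$ but not $y$. We call $G$ \emph{$k$-edge-connected} if $\lambda_G(x,y)\ge k$ for all $x\ne y$.

The threshold $k$ defines two partitions of $V$. The \emph{$k$-edge-connected components} are the classes of the relation $\lambda_G(x,y)\ge k$. The \emph{maximal $k$-edge-connected subgraphs} are given by the maximal sets $X$ for which $G[X]$ is $k$-edge-connected. The second partition refines the first, often strictly. For instance, if $x$ and $y$ are joined by three unweighted paths of length two, then they share a $3$-edge-connected component, yet all maximal $3$-edge-connected subgraphs are single vertices.

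The components can be computed in $m^{1+o(1)}$ time for every $k$~\cite{GH}. The subgraphs have been harder to find. Repeatedly removing a minimum cut takes $\widetilde O(mn)$ time. For unweighted graphs and small $k$, this was improved in~\cite{HKL,CHILP,FNSYY}. Georgiadis, Italiano, Kosinas and Pattanayak~\cite{GIKP} then obtained $O(m)+\widetilde O(k^{O(1)}n^{3/2})$ time, through a reduction to dynamic minimum cut. They also gave a fully dynamic algorithm with $O(n^{3/2}\log n)$ update time for fixed $k$, and an incremental algorithm with $O(m\alpha(m,n)+n^2\alpha(n,n))$ total time for $k=3$.

Saranurak and Yuan~\cite{SY} reached almost-linear time, both statically and decrementally, for $k=\log^{o(1)}n$. Using the dynamic minimum cut algorithm of El-Hayek, Henzinger and Li~\cite{EHL} in the reduction of~\cite{GIKP} extends this range at best to $k=2^{O(\log^{3/4-\gamma}n)}$, for fixed $\gamma>0$. For weighted graphs and arbitrary $k$, the best bound known to us is the randomized $\widetilde O(m\cdot\min\{m^{3/4},n^{4/5}\})$ bound of Nalam and Saranurak~\cite{NS}.

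\subsection{Overview of our results}

We remove the dependence on $k$ from the almost-linear bound.

\begin{enumerate}[label={(\arabic*)}]
\item For every $k$, the maximal $k$-edge-connected subgraphs of a weighted graph can be computed by a Las Vegas algorithm in $m^{1+o(1)}$ expected time (Theorem~\ref{thm:main}).
\item For every $k$, they can be maintained under edge deletions in $m^{1+o(1)}$ total time, with high probability. Testing whether two vertices lie in the same subgraph takes constant time (Theorem~\ref{thm:main}).
\item The exact Bencz\'ur--Karger strengths~\cite{BK} of all edges can be computed in $m^{1+o(1)}$ expected time. In unweighted graphs we also obtain, for every $k$, a fully dynamic algorithm with $(kn)^{1+o(1)}$ update time and an incremental algorithm with $O(m\alpha(m,n))+(kn)^{2+o(1)}$ total time (Section~\ref{sec:applications}).
\item In a fully dynamic unweighted graph, $\min\{\lambda(s,t),c+1\}$ can be reported in $c^{O(1)}m^{o(1)}$ amortized time per update or query, with high probability (Theorem~\ref{thm:oracle}). The deterministic structure of Jin and Sun~\cite{JS} has subpolynomial time for $c=\log^{o(1)}n$, whereas we need $c=\Theta(\log n)$.
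\item An incremental algorithm for $k=3$ with $O(n^{2-\varepsilon})$ total time on sparse graphs would solve B\"uchi games with $M$ edges in $O(M^{2-\varepsilon})$ time (Theorem~\ref{thm:buchi}).
\end{enumerate}

Our main result is $(2)$, from which $(1)$ and $(3)$ follow. The bounds in $(1)$ and $(2)$ are optimal up to the factor $m^{o(1)}$. We do not improve the incremental bound of~\cite{GIKP} for $k=3$, and $(5)$ identifies an obstacle to improving its exponent.

For $(2)$, the difficulty is exactness. Sampling reduces $k$ to $O(\log n)$, but a sample cannot distinguish a cut of value $k-1$ from one of value $k$. We therefore use the sample only to \emph{locate} the cuts that are nearly minimum. These cuts are confined to \emph{regions} of total size $\widetilde O(m)$, and we follow the growth of the regions using $(4)$. In each region, a single decremental flow instance on the true weights waits for a cut to fall below the threshold. A region grows unpredictably, while the flow algorithm accepts only deletions. We reconcile the two with a switching network, in which growth is simulated by deletions.

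For $(4)$, we attach a small cut-preserving graph to each node of a dynamic expander hierarchy that has few boundary edges. This graph is computed locally from those of the node's descendants, and its size does not grow from level to level.

\subsection{More related work}

Several ingredients come from earlier work. Following a cut by pairwise connectivity queries is the approach of~\cite{SY}. A ladder of thresholds with delayed updates is used in~\cite{EHL}, and random roots are used by Roditty and Zwick~\cite{RZ}. Our regions are a dynamic, approximate counterpart of the isolating cuts of Li and Panigrahi~\cite{LP}. He, Huang and Saranurak~\cite{HHS} showed that maximal minimum isolating cuts have small overlap, and Lemma~\ref{lem:light}(b) is of the same kind. Cut-preserving graphs were combined with expanders in~\cite{CDL,JS}, and our local flow step follows~\cite{OZ,SW}. The reduction in $(5)$ is in the spirit of the circuit simulations of~\cite{KSS,CF}. For unrestricted connectivity, the known fully dynamic algorithms for exact minimum cut have polynomial update time; see~\cite{KK}.

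\subsection{Organization}

Section~\ref{sec:prelim} lists the results that we use. Section~\ref{sec:framework} reduces the problem to detecting cuts that are nearly minimum, and Section~\ref{sec:detector} implements this detection. The two data structures that it needs are given in Sections~\ref{sec:monitor} and~\ref{sec:oracle}. Section~\ref{sec:applications} derives $(3)$, Section~\ref{sec:buchi} proves $(5)$, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $N$ is a parameter such that all graph sizes and weights are $N^{O(1)}$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $N^{-C}$, where the constant $C$ may be chosen freely. A factor $N^{o(1)}$ in a running time means that the factor can be made $O(N^{\varepsilon})$ for any fixed $\varepsilon>0$.

We use dynamic connectivity with polylogarithmic amortized update time~\cite{HLT}, together with the following five results.

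\begin{theorem}[\cite{Karger,KS}]\label{thm:sample}
For fixed $\beta$, a connected graph has $N^{O(1)}$ cuts of value at most $\beta$ times the minimum. Moreover, suppose that the graph is $\kappa$-edge-connected and that each unit of weight is kept independently with probability $p=\min\{1,c_0\log N/\kappa\}$, for a large enough constant $c_0$. Then w.h.p.\ every cut keeps between $0.95p$ and $1.05p$ times its weight.
\end{theorem}

\begin{theorem}[\cite{GH}]\label{thm:gh}
A Gomory--Hu tree of a graph with $m$ edges and polynomially bounded integer weights can be computed deterministically in $m^{1+o(1)}$ time. In particular, so can its $k$-edge-connected components.
\end{theorem}

\begin{theorem}[\cite{BCK}]\label{thm:flow}
Consider a directed graph with $m$ arcs and polynomially bounded integer capacities, a source, a sink and an integer $\kappa$. There is a deterministic algorithm that reports, after each of $Q$ arc deletions or capacity decreases, whether a flow of value $\kappa$ still exists. Its total time is $(m+Q)m^{o(1)}$.
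\end{theorem}

Theorems~\ref{thm:gh} and~\ref{thm:flow} require weights that are polynomial in the size of their own input. We therefore apply them only to graphs with at least $N^{\eta}$ edges, for a small constant $\eta>0$. On smaller graphs we compute every answer from scratch with a strongly polynomial algorithm, in $N^{O(\eta)}$ time. In both cases the cost is $N^{o(1)}$ per edge and per update.

\begin{theorem}[Expander hierarchy~\cite{GRST}]\label{thm:tree}
For a fully dynamic unweighted graph $H$, one can explicitly maintain, deterministically and in $N^{o(1)}$ amortized time, a rooted forest $T$ with $O(\log N)$ levels whose leaves are the vertices of $H$. If $V_x$ denotes the set of leaves below a node $x$, then the edge from $x$ to its parent has capacity $d_H(V_x)$. There is an integer $q=N^{o(1)}$ such that, whenever $H$ is connected, $T$ is a tree with the following property. For every $X\subseteq V(H)$, the $2$-colouring $(X,V(H)\setminus X)$ of the leaves extends to a $2$-colouring of $T$ whose bichromatic edges have total capacity at most $q\cdot d_H(X)$.
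\end{theorem}

\begin{theorem}[Cut covering~\cite{KW}]\label{thm:cover}
Given a graph and a set of $P$ terminal vertices, one can find in randomized polynomial time a set of $O(P^3)$ vertices that contains a minimum $(A,B)$-vertex cut for all sets $A,B$ of terminals. Here cuts may contain terminals. The failure probability is exponentially small in the number of vertices.
\end{theorem}

By padding with isolated vertices, we may assume that this algorithm succeeds w.h.p. We also need a classical inequality; see, e.g.,~\cite{Lovasz}.

\begin{lemma}\label{lem:three}
Let $d$ be the cut function of an undirected graph. For all vertex sets $A,B,C$,
\[
d(A)+d(B)+d(C)\ \ge\ d(A\cap B\cap C)+d(A\setminus(B\cup C))+d(B\setminus(A\cup C))+d(C\setminus(A\cup B)).
\]
\end{lemma}
\begin{proof}
Label each vertex with its membership vector in $\{0,1\}^3$. The number of times that an edge is counted on the left is the Hamming distance between the labels of its endpoints. The sets on the right have labels $111,100,010,001$, and any two of these are at distance $2$. Hence an edge counted once on the right has distance at least $1$, and an edge counted twice has distance $2$.
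\end{proof}

\section{A general framework for removing small cuts}\label{sec:framework}

We may assume that $k$ does not exceed the total weight of $G$. Replace each vertex by a path with one copy for every incident edge, and give the path edges weight $k$. These edges are never deleted. Each path is $k$-edge-connected, so the maximal $k$-edge-connected subgraphs of the new graph correspond to those of the old one. From now on, $G$ has at most $2m$ vertices, and \emph{every vertex has at most three incident edges}.

\subsection{The order of the removals}

We remove cuts in an order that involves no random choices, and only when they are nearly minimum. Define thresholds
\[
1=k_0<k_1<\dots<k_L=k,\qquad k_i=\min\{k,\lfloor1.1k_{i-1}\rfloor+1\}.
\]
Then $L=O(\log N)$.

A \emph{run} is started on a vertex set $U$. It keeps a set $S\subseteq U$ of \emph{live} vertices, and initially $S=U$. Whenever $G[S]$ is not $k$-edge-connected, the run performs a \emph{step}. Let $i$ be the least index such that $G[S]$ is not $k_i$-edge-connected, and consider the $k_i$-edge-connected components of $G[S]$.
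\begin{itemize}
\item If some component $S'$ has more than $|U|/2$ vertices, start a new run on $S\setminus S'$ and set $S\leftarrow S'$.
\item Otherwise, end the run and start a new run on each component.
\end{itemize}
We begin with one run on $V$. After the initialization, and after every edge deletion, we perform steps until none applies.

\begin{lemma}\label{lem:runs}
When no step applies, the live sets of the current runs are the vertex sets of the maximal $k$-edge-connected subgraphs. Every vertex takes part in $O(\log N)$ runs.
\end{lemma}
\begin{proof}
The live sets partition $V$. A $k$-edge-connected subgraph of $G[S]$ lies within one $k_i$-edge-connected component of $G[S]$, so no step splits it. Deletions create no new $k$-edge-connected subgraphs. Thus every such subgraph lies in one live set, and when no step applies, each live set induces one. Finally, a run on $U$ starts runs only on sets of size at most $|U|/2$.
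\end{proof}

\subsection{Simulating a run}

Let $\kappa<\kappa'\le1.1\kappa+1$ be positive integers, and let $r\in S$ be a \emph{root}. A \emph{$(\kappa,\kappa')$-detector} is informed of edge deletions in $G[S]$ and of removals of vertices other than $r$ from $S$. It may be \emph{called} whenever $G[S]$ is $\kappa$-edge-connected, and it then returns
\[
D=\{v\in S\setminus\{r\}\mid \lambda_{G[S]}(v,r)<\kappa'\}.
\]
The set $D$ must be removed from $S$ before the next call.

\begin{proposition}\label{prop:detector}
There is a $(\kappa,\kappa')$-detector with the following guarantee. If $S$ initially has $n_0$ vertices, then on any sequence of $O(n_0)$ operations that is fixed in advance, w.h.p.\ it is correct and takes $n_0N^{o(1)}$ total time. For all random choices, each set that it returns is a union of sets $X$ with $d_{G[S]}(X)<\kappa'$.
\end{proposition}

We prove this in Section~\ref{sec:detector}. It implies our main theorem, in which one may take $N=m$.

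\begin{theorem}\label{thm:main}
Let $G$ have $m$ edges, and let $k$ be any positive integer. The maximal $k$-edge-connected subgraphs of $G$ can be maintained under edge deletions so that, w.h.p., all answers are correct and the total time, including initialization, is $mN^{o(1)}$. Testing whether two vertices lie in the same subgraph takes constant time. For a static graph, the subgraphs can be computed by a Las Vegas algorithm in $mN^{o(1)}$ expected time.
\end{theorem}
\begin{proof}
Fix the sequence of deletions. This determines the steps of every run. Consider a run on $U$. We pick a root $r$ uniformly from $S$ and initialize, as detector $i$, a $(k_{i-1},k_i)$-detector for each $i=1,\dots,L$.

Detector $0$ returns the vertices that are not connected to $r$, using dynamic connectivity. Its first call explores all of $G[S]$. At a later call, every component that misses $r$ contains an endpoint of an edge lost since the previous call. So it suffices to test these endpoints and to explore the components that will be returned.

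At the start of the run, and after each deletion in $G[S]$ or step, we call detectors $0,1,\dots,L$ in this order until one returns a set $D\ne\emptyset$. These calls are legal, since detector $i\ge1$ is reached only if $G[S]$ is $k_{i-1}$-edge-connected. If all return $\emptyset$, then no step is due. Otherwise, the index $i$ of the last detector called is the index of the next step, and $S\setminus D$ is the $k_i$-edge-connected component of $r$.

If $|S\setminus D|>|U|/2$, we perform the step by removing $D$. If not, we perform it from scratch using Theorem~\ref{thm:gh}. Should the run continue after that, we \emph{restart} with a new random root and new detectors. The last live set of the run does not depend on the roots, and it has more than $|U|/2$ vertices. Each new root therefore belongs to it with probability more than $1/2$, in which case there is no further restart. So w.h.p.\ there are $O(\log N)$ restarts.

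Given the roots, and as long as all answers are correct, the operations received by a detector do not depend on its random choices. Proposition~\ref{prop:detector} thus applies, and the run takes $|U|N^{o(1)}$ time. By Lemma~\ref{lem:runs}, the total is $mN^{o(1)}$. To answer queries, each vertex stores the run in which it is live.

In the static case, the last assertion of Proposition~\ref{prop:detector} shows that no $k$-edge-connected subgraph is ever split, whatever the random choices. The output is therefore correct if every final live set induces a $k$-edge-connected subgraph. We check this with Theorem~\ref{thm:gh}, and start again if the check fails or the time bound is exceeded.
\end{proof}

Correct answers depend only on the graph. The guarantee therefore also holds when deletions are chosen in response to earlier answers.

\section{Detecting the cuts that are nearly minimum}\label{sec:detector}

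We now prove Proposition~\ref{prop:detector}. In this section $G$ stands for the current graph $G[S]$. We lower every weight that exceeds $\kappa'$ to $\kappa'$. This affects neither $\kappa$-edge-connectivity nor the cuts of value less than $\kappa'$.

\subsection{Light sets and regions}

At initialization we sample an unweighted multigraph $H$ from $G$, with the probability $p$ of Theorem~\ref{thm:sample}. Afterwards, $H$ loses the same edges and vertices as $G$. Every weight is $O(\kappa)$, so w.h.p.\ every edge has $O(\log N)$ copies in $H$. Put
\[
\mu=p\kappa,\qquad \theta=1.2\mu=O(\log N).
\]
An integer below $\kappa'$ is at most $1.1\kappa$, and $1.05\cdot1.1<1.2$. Hence w.h.p., at every call and for all $\emptyset\ne X\subsetneq S$,
\begin{equation}\label{eq:sample}
d_H(X)\ge0.95\mu,\qquad\text{and}\qquad d_G(X)<\kappa'\ \Longrightarrow\ d_H(X)\le\theta .
\end{equation}

Independently of $H$, we give every vertex $v\ne r$ a random \emph{level} $\ell(v)\ge0$, with $\Pr[\ell(v)\ge j]=2^{-j}$. We set $\ell(r)=\infty$. All finite levels are $O(\log N)$ w.h.p.

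A nonempty set $X\subseteq S\setminus\{r\}$ is \emph{light} if $d_H(X)\le\theta$. It is \emph{$j$-light} if, in addition, all its vertices have level at most $j$. We write $u\sim_j v$ if some $j$-light set contains both $u$ and $v$. The \emph{region} of a live vertex $t\ne r$ is
\[
R_t=\{t\}\cup\{v\mid v\sim_{\ell(t)}t\}.
\]
Every light set is contained in a region, namely that of any of its vertices of highest level.

\begin{lemma}\label{lem:light}
W.h.p., the following hold at every call.
\begin{enumerate}[label=(\alph*)]
\item Every light set induces a connected subgraph of $H$.
\item For all $v$ and $j$, the union of the $j$-light sets that contain $v$ is the union of at most two of them.
\item Every $j$-light set has $O(2^j\log N)$ vertices, of which $O(\log N)$ have level $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $H[X]$ has at least two components, then $d_H(X)\ge1.9\mu>\theta$ by~\eqref{eq:sample}.

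(b) Take a smallest subfamily with the same union, and suppose that it has three members. Each has a vertex that lies in neither of the other two, and all three contain $v$. The four sets on the right in Lemma~\ref{lem:three} are then nonempty and avoid $r$. This gives $3.6\mu=3\theta\ge4\cdot0.95\mu$, a contradiction.

(c) By~\eqref{eq:sample} and Theorem~\ref{thm:sample}, there are $N^{O(1)}$ light sets over all calls, and they do not depend on the levels. A fixed set of size $s$ has no vertex of level above $j$ with probability $(1-2^{-j-1})^s$. Next, condition on which of its vertices have level at least $j$. If there are $s'$ of them, then none has level above $j$ with probability $2^{-s'}$. A union bound proves both claims.
\end{proof}

\begin{lemma}\label{lem:regions}
W.h.p., the following hold.
\begin{enumerate}[label=(\alph*)]
\item At every call, each vertex lies in $O(\log^2N)$ regions. Each region $R_t$ induces a connected subgraph of $H$, has $d_H(R_t)=O(\log N)$, and contains $O(\log N)$ vertices of level $\ell(t)$.
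\item If $v\in R_t$ at some call, then $v\in R_t$ at every later call at which $v$ and $t$ are live.
\item There are $O(n_0\log^2N)$ pairs $(t,v)$ such that $v\in R_t$ at some call.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $v\in R_t\setminus\{t\}$ and $\ell(t)=j$, then $t$ lies in the union of the $j$-light sets that contain $v$. By Lemma~\ref{lem:light}(b,c), there are $O(\log N)$ such $t$ for each $j$. The other claims hold because $R_t$ is either $\{t\}$ or the union of at most two $\ell(t)$-light sets that contain $t$.

(b) If $X$ is $j$-light, then its live part at a later call has no more outgoing edges than $X$ had. So that part is $j$-light if it is nonempty.

(c) For each pair, consider the last call at which both vertices are live. By (b), $v\in R_t$ at that call. By (a), there are $O(n_0\log^2N)$ pairs for which this is the last call at which $v$ is live. For the remaining pairs it is the last call at which $t$ is live, so their number is at most the sum of the final region sizes. W.h.p.\ there are $O(n_02^{-j}+\log N)$ vertices of level $j$, and each has a region of size at most $\min\{n_0,O(2^j\log N)\}$. This gives $O(n_0\log N)$ pairs per level.
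\end{proof}

\subsection{Maintaining the regions}

For each level $j$, we apply Theorem~\ref{thm:oracle}, with $c=\lfloor\theta\rfloor$, to a copy of $H$ with two extra vertices $\sigma$ and $z$. We join $z$ to each live vertex of level above $j$ by $c+1$ parallel edges. To \emph{test} whether $u\sim_jv$, we temporarily join $\sigma$ to each of $u$ and $v$ by $c+1$ parallel edges. Then $u\sim_jv$ if and only if $\lambda(\sigma,z)\le c$. A test takes $N^{o(1)}$ amortized time.

For every live $t\ne r$ we keep a \emph{stored region}, which is initially $\{t\}$. We list the edges of $H$ that leave it and its vertices of level $\ell(t)$. For every vertex we list the stored regions that contain it. Removed vertices are dropped from all lists, and their own regions are discarded. By Lemma~\ref{lem:regions}(b), the stored region of $t$ is a subset of $R_t$ at every call.

The operation $\mathtt{refresh}(t)$ examines the outside neighbours $v$ of the stored region in $H$. It adds $v$ if $v\sim_{\ell(t)}t$, and then goes on to examine the neighbours of $v$. Since $H[R_t]$ is connected, it ends with the stored region equal to $R_t$. It makes $O(\log N)$ tests, plus $O(1)$ tests for each vertex added.

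It remains to decide which regions to refresh. At the first call, every vertex is a \emph{seed}. At a later call, the seeds are the live endpoints of the edges that $H$ has lost since the previous call. There are $O(n_0)$ seeds in total. We process the seeds one at a time, and for each seed $a$ we run Algorithm~\ref{alg:search} at every level $j$. The search jumps over known regions instead of traversing them.

\begin{algorithm}[h]
\caption{\textsf{Refresh the regions of level $j$ that contain the seed $a$}}\label{alg:search}
\DontPrintSemicolon
\textbf{procedure} $\mathtt{search}(a,j)$\;
$Q\leftarrow\{a\}$ \tcp*{no vertex enters $Q$ twice}
\While{$Q\ne\emptyset$}{
  extract a vertex $v$ from $Q$\;
  \If{$v\sim_ja$}{
    $I\leftarrow\{t\mid \ell(t)\le j,\ v\text{ is in the stored region of }t,\ t\sim_{\ell(t)}a\}$\;
    \lIf{$I=\emptyset$}{\emph{expand} $v$: put its neighbours in $H$ into $Q$}
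    \ForEach{$t\in I$ that has not been opened in this search}{
      \emph{open} $t$: call $\mathtt{refresh}(t)$, and put into $Q$ the outside neighbours of $R_t$ in $H$ and the vertices of level $j$ in $R_t$\;
    }
  }
}
\end{algorithm}

\begin{lemma}\label{lem:search}
After the searches of a call, every stored region equals the true region. Over all calls, the searches make $n_0\log^{O(1)}N$ tests.
\end{lemma}
\begin{proof}
We first show that $\mathtt{search}(a,j)$ opens every $t$ with $\ell(t)=j$ and $t\sim_ja$. Let $X$ be a $j$-light set that contains $a$ and $t$. Let $Y$ consist of the expanded vertices and the regions of the opened vertices. Every vertex of $X$ that enters $Q$ ends up in $Y$, and in particular $a\in Y$. Every outside neighbour of $Y$ enters $Q$. Since $H[X]$ is connected, it follows that $X\subseteq Y$. Thus $t$ was expanded or lies in an opened region, and in either case it entered $Q$. When $t$ is extracted we have $t\in I$, so $t$ is opened.

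Now suppose that the stored region of $t$ misses a vertex of $R_t$ at the start of a call. Then some $\ell(t)$-light set $X\ni t$ is not contained in the stored region. This set contains a seed $a$, for otherwise it would have had the same outgoing edges at the previous call and would already be stored. Hence $t\sim_{\ell(t)}a$, and $t$ is opened.

We turn to the number of tests. Each extracted vertex costs $O(\log^2N)$ tests. A search opens only vertices whose region contains $a$, so it opens $O(\log^2N)$ vertices. Each opening puts $O(\log N)$ vertices into $Q$, and each expansion puts at most three. The vertices added by refreshes are bounded by Lemma~\ref{lem:regions}(c). So it suffices to count the expansions.

Suppose that $v$ is expanded in $\mathtt{search}(a,j)$. Take a $j$-light set that contains $a$ and $v$, and let $t$ be a vertex of highest level in it. Then $\ell(t)\le j$, $t\sim_{\ell(t)}a$ and $v\in R_t$. Since $I=\emptyset$, the vertex $v$ is not yet in the stored region of $t$. By the first paragraph, it is added before the searches from $a$ are over. We charge the expansion to $(t,v)$. Each pair is charged for only one seed, and at most once per level. Lemma~\ref{lem:regions}(c) completes the proof.
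\end{proof}

\subsection{Finding the cuts exactly}

For each live $t\ne r$ we keep a \emph{monitor} for its stored region $R$. The monitor raises an alarm once there is a set $X$ with $t\in X\subseteq R$ and $d_G(X)<\kappa'$. By Lemma~\ref{lem:monitor} below, its total cost is $N^{o(1)}$ for each vertex that ever enters $R$.

At a call, we first update the regions and the monitors. For every $t$ whose alarm has been raised, we form $G_t$ from $G$ by contracting $S\setminus R_t$ to a vertex $z$. Using Theorem~\ref{thm:gh}, we compute
\[
D_t=\{v\in R_t\mid\lambda_{G_t}(v,z)<\kappa'\},
\]
and we return the union of these sets.

\begin{proof}[Proof of Proposition~\ref{prop:detector}]
The set $D_t$ is the union of all $X\subseteq R_t$ with $d_G(X)<\kappa'$. This proves the last assertion of the proposition. Since $r\notin R_t$, it also gives $D_t\subseteq D$.

Conversely, let $v\in D$. Then $v$ lies in a set $X\not\ni r$ with $d_G(X)<\kappa'$. By~\eqref{eq:sample}, $X$ is light, so $X\subseteq R_t$ for a vertex $t\in X$ of highest level. The alarm of $t$ has been raised, and $v\in D_t$. Thus the returned set is $D$.

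If the alarm of $t$ has been raised, then $t\in D_t$, and so $t$ is removed before the next call. Hence $D_t$ is computed at most once for each $t$. By Lemma~\ref{lem:regions}(c), these computations, the monitors and the lists take $n_0N^{o(1)}$ time in total. The same bound holds for the tests, by Lemma~\ref{lem:search}.
\end{proof}

\section{A data structure for growing regions}\label{sec:monitor}

\begin{lemma}\label{lem:monitor}
Let every vertex of $G$ have at most three incident edges, each of weight at most $\kappa'$. Starting from $R=\{t\}$, allow vertices to be added to $R$ and edges incident with $R$ to be deleted. One can deterministically detect the first time that some set $X$ with $t\in X\subseteq R$ has $d_G(X)<\kappa'$. The total time is $N^{o(1)}$ per vertex of $R$.
\end{lemma}

Removing a vertex from $S$ is handled by deleting its edges. We may assume that a bound $M$ on $|R|$ is known, by doubling it and rebuilding when necessary.

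\medskip\noindent\textbf{(a) Representation}

We use the nonblocking network of Clos~\cite{Clos}. For an integer $B\ge2$, the directed graph $C_h$ has $B^h$ inputs and $B^h$ outputs. The graph $C_0$ is a single arc. To build $C_h$, take $2B-1$ copies of $C_{h-1}$, and split the inputs and the outputs of $C_h$ into groups of size $B$. Every input in group $g$ has an arc to input $g$ of every copy. Output $g$ of every copy has an arc to every output in group $g$.

Given an unused input and an unused output, we can join them by a path that is vertex-disjoint from all paths chosen earlier. Indeed, the other inputs in the group occupy at most $B-1$ copies, and so do the other outputs. We choose a remaining copy and recurse in it, which takes $O(Bh)$ time overall. Take $B=2^{\lceil\sqrt{\log_2(3M)}\rceil}$ and the least $h$ with $B^h\ge3M$. Then $C_h$ has $O(2^hB^{h+1})=M^{1+o(1)}$ arcs.

Our flow network consists of $C_h$, a sink $z$, and $M$ nodes called \emph{slots}. Each slot owns three inputs and three outputs. It has an arc to each of its inputs and an arc from each of its outputs. Every node other than $z$ has an arc to $z$, called its \emph{anchor}. All arcs initially have capacity $\kappa'$. The source is the first slot, which is given to $t$. We use Theorem~\ref{thm:flow} to monitor whether a flow of value $\kappa'$ exists.

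\medskip\noindent\textbf{(b) Operations}

To add a vertex $v$, give it an unused slot and delete the anchor of that slot. Assign one input and one output of the slot to each edge $e$ at $v$, and lower the capacity of the arc into that input to the weight of $e$. Delete the arcs into unassigned inputs of the slot.

If the other endpoint $u$ of $e$ is already in $R$, we also \emph{route} $e$ in both directions. To route it from $v$ to $u$, choose a path from the input of $e$ at $v$ to the output of $e$ at $u$, disjoint from all earlier paths. Delete all arcs that leave nodes of this path, including their anchors, except for the path arcs and the final arc into the slot of $u$.

To delete an edge $e$, delete the at most two arcs that enter its inputs.

\medskip\noindent\textbf{(c) Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:monitor}]
In a cut of capacity less than $\kappa'$, every node that still has its anchor is on the side of $z$. We may therefore merge these nodes into $z$. What remains consists of the slots of $R$ and the following connections. An edge that leaves $R$ is an arc to $z$ whose capacity is the weight of the edge. An edge inside $R$ is a pair of directed paths, one in each direction, each with the weight of the edge as its bottleneck. Thus, after each operation, the network has a cut of capacity less than $\kappa'$ if and only if a set $X$ as in the lemma exists.

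We only delete arcs and decrease capacities. So the flow value in the middle of an operation is at least its value at the end, and there are no false alarms. There are $M^{1+o(1)}$ updates, and Theorem~\ref{thm:flow} gives the time bound.
\end{proof}

\section{A fully dynamic algorithm for pairwise edge-connectivity}\label{sec:oracle}

\begin{theorem}\label{thm:oracle}
For every integer $c\ge1$, there is a data structure that maintains an unweighted multigraph $H$ under edge insertions and deletions and, given distinct vertices $s$ and $t$, returns $\min\{\lambda_H(s,t),c+1\}$. Each answer is correct w.h.p. The amortized time is $c^{O(1)}N^{o(1)}$ per operation, and per vertex and edge of the initial graph.
\end{theorem}

Parallel edges can be subdivided using spare vertices. We may also assume that $H$ is connected. Indeed, with dynamic connectivity we can keep one vertex of each component joined to an extra hub by a single edge. This needs $O(1)$ additional updates per operation and does not affect edge-connectivities within a component. Queries across components have answer $0$.

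\medskip\noindent\textbf{(a) Representation}

Let $T$ be the tree of Theorem~\ref{thm:tree}. During a query, we join a new vertex $\sigma$ to $s$ and a new vertex $z$ to $t$, each by $c+1$ parallel edges. These additions are not passed to $T$ and are not counted in $d_H$. The \emph{cost} of $X\subseteq V(H)$ is the number of edges, including the new ones, that leave $X\cup\{\sigma\}$. The answer to the query is the minimum cost.

A node $x$ of $T$ is \emph{thin} if $d_H(V_x)\le qc$. In particular, the root is thin. The \emph{terminal edges} of a thin node $x$ are the edges with exactly one endpoint in $V_x$, including those at $\sigma$ and $z$. There are at most $P=qc+2c+2$ of them. The \emph{parts} of $x$ are its maximal thin proper descendants. If $x$ is not a leaf, its \emph{core} consists of the vertices of $V_x$ that lie below no part.

For each thin node $x$ we store a graph $M_x$, obtained from $H[V_x]$ by identifying vertices and discarding loops. We also store the node of $M_x$ at which each terminal edge ends. The graph $M_x$ will have at most $Z=O(P^3)$ nodes and edges. A vertex set \emph{respects} $M_x$ if it does not separate two identified vertices. At every query we guarantee the following.

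\begin{property}\label{prop:respect}
For every set $X$ of cost at most $c$, there is a set that agrees with $X$ outside $V_x$, respects $M_x$, and costs no more than $X$.
\end{property}

For the root $x$, this means that the query is answered by a minimum $\sigma$--$z$ cut in $M_x$ together with its terminal edges.

\medskip\noindent\textbf{(b) Operations}

For a thin leaf, $M_x$ is a single node. For any other thin node $x$, we compute $M_x$ from the graphs of its parts. Let $K$ be obtained from $H[V_x]$ by making the identifications of $M_y$ in every part $y$, and by identifying the core, if nonempty, to one node. The graph $K$ may be large, and we never build it. For a set $A$ of its nodes, let $\pi(A)$ be the number of terminal edges of $x$ that end in $A$. Put $\delta=1/(qcZ+1)$.

\emph{Step 1.} Find a set $A$ of non-core nodes that minimizes
\[
g(A)=d_K(A)-\pi(A)+\delta|A|.
\]
Since $g(\emptyset)=0$, we have $|A|\le P/\delta$. Identify all nodes outside $A$, and call the resulting graph $K'$.

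\emph{Step 2.} Attach the terminal edges to $K'$ as pendant edges with distinct outer endpoints. Apply Theorem~\ref{thm:cover} to the line graph, with the pendant edges as terminals. Vertex cuts in the line graph are edge cuts between outer endpoints. We thus obtain a set $C$ of $O(P^3)$ edges that contains a minimum cut for every bipartition of the outer endpoints. Contract all non-terminal edges outside $C$, and identify all nodes that are left without incident edges. The result is $M_x$. Its size is $O(P^3)$, independently of $\delta$ and of the sizes of the graphs $M_y$.

\medskip\noindent\textbf{(c) Analysis}

\begin{lemma}
At every query, w.h.p.\ all thin nodes satisfy Property~\ref{prop:respect}.
\end{lemma}
\begin{proof}
We use induction from the leaves, for which the claim is trivial. Let $X$ have cost at most $c$. The parts $y$ of $x$ have disjoint sets $V_y$. By applying the property to them one after another, we may assume that $X$ respects every $M_y$.

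Since $d_H(X)\le c$, Theorem~\ref{thm:tree} gives a colouring of $T$ that extends $X$ and whose bichromatic edges have total capacity at most $qc$. The edge above a node that is not thin cannot be bichromatic. Hence the core, and the parent of every part, have the colour of $x$. If a part $y$ has a leaf of the other colour, then some edge of the subtree of $y$, or the edge above $y$, is bichromatic. As $H$ is connected, this edge has capacity at least $1$, unless $V_y=V(H)$ and $y$ is the only part. So at most $qc$ parts have such a leaf. It follows that $X$ induces a colouring of $K$ in which the set $Y$ of nodes not coloured like $x$ avoids the core and has $|Y|\le qcZ$.

Recolour the nodes of $Y\setminus A$ with the colour of $x$. The number of cut terminal edges increases by at most $\pi(Y\setminus A)$. By submodularity and $g(A)\le g(A\cup Y)$,
\[
d_K(Y\cap A)-d_K(Y)\ \le\ d_K(A)-d_K(A\cup Y)\ \le\ -\pi(Y\setminus A)+\delta|Y\setminus A|.
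\]
The cost therefore increases by at most $\delta|Y|<1$. Costs are integers, so it does not increase. All nodes outside $A$ now have the same colour, which gives a colouring of $K'$.

Finally, keep the colours outside $V_x$ fixed. They define a bipartition of the outer endpoints of the terminal edges. Choose a minimum cut for this bipartition within $C$, and recolour $K'$ accordingly, giving a common colour to all pieces that contain no outer endpoint. The cost does not increase, and the resulting set respects $M_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
It remains to bound the time. To list the terminal edges, give the edges of $H$ distinct nonzero labels $a$ in a field of characteristic $2$ and size $N^{O(1)}$. At each node $x$, keep the sum of the vectors $(a,a^3,\dots,a^{2qc-1})$ over all incidences between edges and vertices of $V_x$. Edges inside $V_x$ cancel. If $x$ is thin, the remaining edges are recovered by BCH decoding in $(qc\log N)^{O(1)}$ time. Each change to $H$ or $T$ affects $O(\log N)$ of these sums.

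A non-core node of $K$ belongs to some $M_y$ and has at most $Z+P$ incident edges. We can list them from $M_y$ and the terminal edges of $y$. For the other endpoint of such a terminal edge, we walk up $T$ to determine whether it lies in a part, in the core, or outside $V_x$.

Step 1 is a minimum cut problem. Each terminal edge supplies one unit, and each edge of $K$ has capacity $1$. Each non-core node can absorb $\delta$, and the core can absorb any amount. We use at most $P/\delta$ augmenting paths of value $\delta$. A search for a path stops at the first node that can still absorb flow. It therefore scans only saturated nodes, of which there are at most $P/\delta$. The nodes reached by the last, unsuccessful search form $A$. Thus Step 1 takes $(P\log N)^{O(1)}$ time and produces a graph $K'$ of size $P^{O(1)}$. Step 2 takes $(P\log N)^{O(1)}$ time as well.

The construction of $M_x$ depends only on the subtree of $x$ and on the edges incident with $V_x$. Each change to $T$ or to an edge, including the edges at $\sigma$ and $z$, thus invalidates the graphs of $O(\log N)$ ancestors. We mark these nodes and, at the next query, recompute the thin ones from the bottom up. Since $T$ undergoes $N^{o(1)}$ amortized changes per update and $P=cN^{o(1)}$, the bound follows.
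\end{proof}

\section{Edge strengths and other update models}\label{sec:applications}

The \emph{strength} of an edge is the largest $k$ such that its endpoints lie in the same maximal $k$-edge-connected subgraph~\cite{BK}.

\begin{corollary}
The exact strengths of all edges can be computed by a Las Vegas algorithm in $m^{1+o(1)}$ expected time.
\end{corollary}
\begin{proof}
Suppose that all strengths lie in $[a,b]$ with $a<b$. Compute the maximal $k$-edge-connected subgraphs for $k=\lceil(a+b)/2\rceil$. The edges inside them keep their strengths in the disjoint union of these subgraphs, and we recurse there with $[k,b]$. Contracting the subgraphs preserves the maximal $k'$-edge-connected subgraphs for all $k'\le k$. So the other edges keep their strengths in the contracted graph, and we recurse there with $[a,k-1]$. The recursion has depth $O(\log m)$, and every edge occurs at most once at each depth. We apply Theorem~\ref{thm:main} throughout with $N=m$.
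\end{proof}

Combining Theorem~\ref{thm:main} with the structural results of~\cite{GIKP} gives the following bounds.

\begin{corollary}
Consider unweighted multigraphs with $n$ vertices and $n^{O(1)}$ edges. For every $k$, the maximal $k$-edge-connected subgraphs can be
\begin{enumerate}[label=(\alph*)]
\item computed in $O(m)+(kn)^{1+o(1)}$ expected time;
\item maintained under $m$ insertions and queries in $O(m\alpha(m,n))+(kn)^{2+o(1)}$ expected total time;
\item maintained under insertions and deletions in $(kn)^{1+o(1)}$ expected time per update, with constant query time.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) By~\cite[Section~7]{GIKP}, a subgraph with $O(kn\log n)$ edges and the same maximal $k$-edge-connected subgraphs can be found in linear time.

(b) Keep the current subgraphs contracted, using a disjoint-set structure. By~\cite[Section~3.1]{GIKP}, the contracted graph has $O(kn)$ edges, and only $O(kn)$ insertions join distinct subgraphs. Recompute after each such insertion.

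(c) By~\cite[Section~7]{GIKP}, one can find in $O(m\log^2n)$ time a subgraph with $O(kn)$ edges that has the same maximal $k$-edge-connected subgraphs and contains all edges between them. It has the same contracted graph as the original, so it can replace the original in any union of graphs. Sparsification~\cite{EGIN}, applied as in~\cite[Section~9]{GIKP}, thus maintains a graph with $O(kn)$ edges and the correct subgraphs in $\widetilde O(kn)$ time per update. We run the static algorithm on it after every update.
\end{proof}

\section{The incremental problem and B\"uchi games}\label{sec:buchi}

A \emph{B\"uchi game} consists of a directed graph in which every vertex has a successor, a partition $(V_0,V_1)$ of its vertices, and a target set $F$. A token moves along the edges, and player $i$ chooses its move at the vertices of $V_i$. The task is to find the starting vertices from which player $0$ can force infinitely many visits to $F$. For sparse games, the best bounds known to us are quadratic, up to logarithmic factors~\cite{CH}.

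\begin{theorem}\label{thm:buchi}
Suppose that the maximal $3$-edge-connected subgraphs of an unweighted multigraph can be maintained under $M$ vertex insertions, edge insertions and queries in total time $\tau(M)$. Then B\"uchi games with $M$ edges can be solved in time $\tau(O(M))+O(M)$.
\end{theorem}
\begin{proof}
Say that a set $Y$ \emph{traps} a vertex of $V_0$ if it contains all of its successors, and a vertex of $V_1$ if it contains at least one. The classical algorithm (see~\cite{CH}) starts with $A=F$. It computes the largest set $Y$ that avoids $A$ and traps all its own vertices, removes from $A$ the vertices trapped by $Y$, and repeats. When $A$ no longer changes, player $0$ wins exactly outside $Y$.

The set $Y$ is the greatest solution of a system of monotone Boolean equations, in which the constants $[v\notin A]$ switch from false to true. Write this system as a cyclic circuit with $O(M)$ gates. Each gate is an AND of two inputs or an OR of at most two inputs. We can arrange that each gate feeds at most two wires and that no gate feeds itself.

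We build a graph with a root $\rho$ and one gadget per gate. A gadget consists of the three paths
\[
(u,a,u'),\qquad(u,b,o_1,c,u'),\qquad(u,d,o_2,e,u'),
\]
together with edges from $\rho$ to $c,d,e,o_1,o_2$. The inputs of an AND gate enter at $a$ and $b$, one at each. All inputs of an OR gate enter at $a$, and its vertex $b$ is joined to $\rho$. A wire is an edge from $o_1$ or $o_2$ of the feeding gadget, each of which is used at most once. A constant input is an edge from $\rho$, inserted when the constant becomes true. Let $C$ be the maximal $3$-edge-connected subgraph that contains $\rho$. We claim that $C$ consists of $\rho$ and the gadgets of the gates that are true in the greatest solution.

First consider the subgraph induced by $\rho$ and the true gadgets, and let $X\not\ni\rho$ be a nonempty set of its vertices. Every gadget that meets $X$ has at least two path edges or edges to $\rho$ leaving $X$. So we may assume that $X$ lies in one gadget. If $X$ is the whole gadget or $X\subseteq\{u,u'\}$, at least three edges leave it. Otherwise, two path edges leave $X$, and $X$ contains a vertex other than $u,u'$. Since the gate is true, this vertex has an edge to $\rho$ or to another true gadget. Thus the subgraph is $3$-edge-connected.

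Conversely, every vertex of $C$ other than $\rho$ has at least three incident edges in $C$. If no input edge at $a$ comes from $C$, this excludes $a$ from $C$, then $u,u'$, then $b,c,d,e$, and finally $o_1,o_2$. For an AND gate whose input at $b$ does not come from $C$, it excludes $b$, then $u$, then $a$, and the rest as before. So declaring true the gates whose gadgets meet $C$ gives each of them the inputs that it needs. These gates are therefore true in the greatest solution, which proves the claim.

When a constant switches, every newly true gate is reached from it through newly true gates. Otherwise the unreached ones, together with the previously true gates, would already have supported each other. A search along the wires, with one query per wire examined, thus finds all newly true gates. Each gate becomes true at most once, so the classical algorithm is simulated with $O(M)$ insertions and queries.
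\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that the maximal $k$-edge-connected subgraphs of a weighted graph can be computed, and maintained under deletions, in almost-linear time for every $k$. The exact edge strengths can be computed within the same bound.

Three questions remain open. The first is whether the factor $m^{o(1)}$ can be made polylogarithmic; in our algorithm it comes from the flow algorithms, the switching network and the expander hierarchy. The second is whether the same bound can be achieved deterministically for every $k$. The third is whether the incremental problem can be solved in truly subquadratic time. By Theorem~\ref{thm:buchi}, a positive answer for $k=3$ would also give such an algorithm for B\"uchi games.

\end{document}
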